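# A short proof that free orthogonal quantum groups give full prime factors, for every parameter matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vaes and Vergnioux proved that the von Neumann algebra of $A_o(F)$ is a full, generalized solid factor and that its reduced C\*-algebra is simple, under norm conditions on $F$. We give a short proof that works for every $F$ of size at least 3. Factoriality follows from a planarity argument and Schur orthogonality. Exactness and the Akemann–Ostrand property follow from associativity and a multiplicative domain argument.

## 1. Results

Let $F\in GL_N(\mathbb C)$ satisfy $F\bar F=\pm1$. Let $\mathrm{Pol}$ be the Hopf $*$-algebra of $A_o(F)$, generated by the entries of a unitary matrix $u$ with $u=F\bar uF^{-1}$. Let $h$ be the Haar state and $L^2\supset\mathrm{Pol}$ its GNS space. Write $A\subset M\subset B(L^2)$ for the reduced C\*-algebra and the von Neumann algebra. The right regular representation generates $A^\circ=\mathcal JA\mathcal J$, where $\mathcal J$ is the modular conjugation.

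Put $Q=F^t\bar F$, and let $\Gamma\subset\mathbb R_+^*$ be the group generated by the eigenvalues of $Q\otimes Q^{-1}$. The algebra $M$ is *generalized solid* if $B'\cap M$ is injective for every diffuse subalgebra $B$ that is the range of a faithful normal conditional expectation.

**Theorem 1.** *Let $N\ge3$.*

1. *$A$ is exact and has the Akemann–Ostrand property (AO): the product map $A\odot A^\circ\to B(L^2)/K(L^2)$ is continuous for the minimal tensor norm. This part also holds for $N=2$.*
2. *$C^*(A,A^\circ)$ contains the compact operators.*
3. *$M$ is a full, generalized solid, prime factor.*
4. *The state $h$ is almost periodic, its centralizer satisfies $M_h'\cap M=\mathbb C$, and $\mathrm{Sd}(M)=\Gamma$. The type of $M$ is $\mathrm{II}_1$ if $Q=1$, $\mathrm{III}_\lambda$ if $\Gamma=\lambda^{\mathbb Z}$ with $0<\lambda<1$, and $\mathrm{III}_1$ otherwise.*

**Theorem 2.** *For $N\geq3$, the algebra $A$ is simple, and $h$ is its only KMS state for the modular group $\sigma^h$.*

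### Previous results

Parts 2–4 of Theorem 1, without the centralizer statement, are the main theorem of Vaes and Vergnioux [VV, Theorem 7.1]. They assume $\|F\|^2\le \operatorname{Tr}(FF^*)/\sqrt5$. They prove Theorem 2 when $\|F\|^8\le\frac38\operatorname{Tr}(FF^*)$, and state their belief that both conditions are superfluous. Their proof uses an amenable boundary action, estimates on Jones–Wenzl projections, an explicit spectral gap computation and, for simplicity, rapid decay.

Part 1 is [VV, Corollary 4.7]. Vergnioux [Ve] had proved (AO) using related estimates on intertwiners, and [VV, §6] gives a second proof of exactness by monoidal equivalence. For $Q=1$, Fima and Vergnioux [FV] strengthened fullness, using the estimates of [VV], and Caspers [Ca] approached (AO) through Riesz transforms. The recent paper [AV] still records the restriction on $F$ for simplicity. I know of no earlier proof of factoriality or simplicity for all $F$.

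### What is new

Both norm conditions are removed, and the proof is simpler. Theorem 1 is proved without a boundary, Jones–Wenzl recursions or estimates, $3j$-symbols, or a spectral gap computation. Two observations replace them.

* Conjugating a coefficient by a long word produces only long coefficients, apart from a few explicit exceptions. Two choices of word have linearly independent exceptions (§3).
* For exactness and (AO), it suffices to compute one compression of a creation operator. Associativity does this exactly, and unitarity of $u$ does the rest (§4).

The proof of Theorem 1 ends in §5. Theorem 2 is proved in §6 and uses one classical Temperley–Lieb formula in addition. No result of [VV] is used. Their theorems about the boundary itself are neither needed nor reproved.

Conjugation by long words goes back to Powers [Po] and, for $A_u(F)$, to Banica [Ba2]. Word-splitting isometries appear in [Ve] and, for exactness of free products, in [Dy]. The use of unitary generators and multiplicative domains follows Pisier [Pi]. The last step of §6 adapts the argument of [VV] that combines spectral gap with rapid decay.

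## 2. Standard facts and notation

Replacing $F$ by $vFv^t$ with $v$ unitary does not change the quantum group. By the normal form in [BDV, §5], we may therefore assume
$$Fe_i=t_ie_{\bar i},\qquad \bar i=N+1-i .$$
Then $Q$ is diagonal, with entries $Q_i=|t_i|^2=Q_{\bar i}^{-1}$. We arrange that $Q_1=r:=\|Q\|$. Define $q\in(0,1]$ by $q+q^{-1}=\operatorname{Tr}Q$.

Let $H=\mathbb C^N$. For words $I=i_1\cdots i_m$ and $J=j_1\cdots j_m$, put
$$e_I=e_{i_1}\otimes\cdots\otimes e_{i_m},\qquad u_{IJ}=u_{i_1j_1}\cdots u_{i_mj_m},\qquad \bar I=\bar i_m\cdots\bar i_1.$$
Define $t_I$ and $Q_I$ multiplicatively, and let $Q$ act on $H^{\otimes m}$ as $Q^{\otimes m}$. The matrix $(u_{IJ})$ is unitary, $\sigma^h_s(u_{IJ})=(Q_IQ_J)^{\mathrm is}u_{IJ}$, and
$$u_{IJ}^*=\frac{t_J}{t_I}\,u_{\bar I\bar J},\qquad h(u_{IJ}\,b)=Q_IQ_J\,h(b\,u_{IJ})\quad(b\in M).\tag{1}$$
If $\rho(b)$ denotes right multiplication by $b\in\mathrm{Pol}$, then $\mathcal Ju_{ij}\mathcal J=(Q_iQ_j)^{-1/2}\rho(u_{ij}^*)$.

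We use Banica's description of the representations [Ba1].

* Intertwiners between tensor powers of $H$ are spanned by Temperley–Lieb diagrams. These are noncrossing pairings, with cups $t=\sum_i t_ie_i\otimes e_{\bar i}$ and caps $t^*$. They commute with $Q$.
* The irreducible representations are the spaces $H_n\subset H^{\otimes n}$ of vectors killed by every cap on two adjacent legs.
* The fusion rules are $H_m\otimes H_n\cong\bigoplus_{l=0}^{\min(m,n)}H_{m+n-2l}$.

The quantum dimension of $H_n$ is
$$d_n=\operatorname{Tr}(Q^{\pm1}|_{H_n})=[n+1]:=q^{-n}+q^{-n+2}+\dots+q^n.$$

For $\xi,\eta\in H^{\otimes n}$, write $u(\xi,\eta)=\sum\overline{\xi_I}\,\eta_Ju_{IJ}$. Then $u(\xi,\eta)u(\xi',\eta')=u(\xi\otimes\xi',\eta\otimes\eta')$, and $u(\xi,T\eta)=u(T^*\xi,\eta)$ for intertwiners $T$.

Let $L_n$, the *level* $n$, be the span of the $u(\xi,\eta)$ with $\xi,\eta\in H_n$. We have $L^2=\bigoplus L_n$, with projections $E_n$. For vectors in $H_n$, Schur orthogonality reads
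$$\langle u(\xi,\eta),u(\xi',\eta')\rangle=d_n^{-1}\langle\xi',Q^{-1}\xi\rangle\langle\eta,\eta'\rangle.\tag{2}$$
Inner products are linear in the second variable, and $\|a\|_2^2=h(a^*a)$. We abbreviate "unital completely positive" to ucp.

## 3. Conjugation by long words

Assume $N\geq3$. Since $\prod_i Q_i=1$, the arithmetic–geometric mean inequality gives $\sum_{i\ne j}Q_iQ_j\ge N(N-1)\geq6$. Hence $\operatorname{Tr}(Q^2)\le(q+q^{-1})^2-6<q^{-2}$, that is,
$$\theta:=q\sqrt{\operatorname{Tr}(Q^2)}<1.\tag{3}$$

For $a\in\mathrm{Pol}$, a word $I$ of length $m$ and a set $S$ of words of length $m$, put
$$a_{I,S}=\sum_{J\in S}Q_IQ_J\,u_{IJ}^*\,a\,u_{IJ}.$$
Say that $a$ *decays* if one can choose a word $I$ of each length $m$ so that $\sup_S\|a_{I,S}\|_2=O(\theta^m)$.

**Lemma 3.** *For $k\ge1$, the space $L_k$ is spanned by decaying elements.*

*Proof.* Name three letters $x=1$, $y=N=\bar x$ and $f=2$. We use the two families of words
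$$I=y^m\qquad\text{and}\qquad I=fy^{m-1}\qquad(m\geq k).$$
In both cases $e_I,e_{\bar I}\in H_m$. Let $I_s$ be the prefix of $I$ of length $s$. Call the concatenations $I_s\overline{I_{k-s}}$, for $0\le s\le k$, the *exceptional words* of the family. They do not depend on $m$.

Fix one family. Let $\xi,\eta\in H_k$, with $\xi\perp e_w$ for every exceptional word $w$. Steps 1 and 2 show that $a=u(\xi,\eta)$ decays.

*Step 1: the vector $\zeta=e_{\bar I}\otimes\xi\otimes e_I$ has no component of type $H_n$ with $n<2m-k$.*

It suffices to show that every diagram from $2m+k$ legs to $n$ legs kills $\zeta$. Such a diagram has more than $k$ caps. If a cap joins two legs in the same one of the three blocks of $\zeta$, then some cap joins two adjacent legs in that block, and we get zero.

Otherwise, since at most $k$ caps touch $\xi$, some cap joins the two outer blocks. It encloses every leg of $\xi$. By planarity, for some $s$, the first $s$ legs of $\xi$ are joined by nested caps to the last $s$ legs of $e_{\bar I}$. The other $k-s$ are joined to the first $k-s$ legs of $e_I$. These caps produce a multiple of $\langle e_w,\xi\rangle$ with $w=I_s\overline{I_{k-s}}$, which is zero.

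*Step 2: the norm estimate.*

By (1), $a_{I,S}=u(\zeta,\eta')$, where
$$\eta'=\sum_{J\in S}Q_IQ_J\frac{t_J}{t_I}\,e_{\bar J}\otimes\eta\otimes e_J,\qquad \|\eta'\|^2\le Q_I\operatorname{Tr}(Q^3)^m\|\eta\|^2.$$
Decompose $H^{\otimes(2m+k)}$ orthogonally into irreducibles. Apply (2) to each summand, then Cauchy–Schwarz. By Step 1,
$$\|a_{I,S}\|_2^2\le d_{2m-k}^{-1}\,\|Q^{-1/2}\zeta\|^2\,\|\eta'\|^2 .$$
Here $\|Q^{-1/2}\zeta\|=\|Q^{-1/2}\xi\|$ and $d_{2m-k}^{-1}\le q^{2m-k}$. Also $Q_I\le r^{2-m}$ and $\operatorname{Tr}(Q^3)\le r\operatorname{Tr}(Q^2)$. So the right side is $O(\theta^{2m})$, uniformly in $S$.

*Step 3: the two families suffice.*

Consider the words $w$ of length $k$ with no consecutive letters $xy$. We claim that the orthogonal projections of the $e_w$ onto $H_k$ form a basis.

They span: modulo $t$, any occurrence of $xy$ can be replaced by a combination of lexicographically larger pairs. Their number satisfies $c_{k+1}=Nc_k-c_{k-1}$, with $c_0=1$ and $c_1=N$. By the fusion rules, so does $\dim H_k$. This proves the claim.

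No exceptional word contains $xy$. Those of the first family are $y^sx^{k-s}$, while those of the second all contain $f$ or $\bar f$. So the two sets of exceptional words project onto disjoint parts of this basis. Their spans $B_1,B_2\subset H_k$ have zero intersection, and therefore
$$H_k=(H_k\ominus B_1)+(H_k\ominus B_2).$$
Steps 1 and 2 apply to every $\xi$ in either summand. ∎

**Proposition 4.** *Let $z\in M$. Suppose there is a uniformly bounded family $z_{I,\lambda}\in M$ such that $z\,u_{IJ}=u_{IJ}\,z_{I,Q_J}$ for all words $I,J$ of equal length. Then $z$ is a scalar.*

*Proof.* Let $I$ have length $m$, and put $S_\lambda=\{J:|J|=m,\ Q_J=\lambda\}$. At most $(m+1)^N$ of these sets are nonempty. By unitarity and (1),
$$h(za)=\sum_Jh(z\,u_{IJ}u_{IJ}^*a)=\sum_Jh(u_{IJ}\,z_{I,Q_J}u_{IJ}^*a)=\sum_\lambda h(z_{I,\lambda}\,a_{I,S_\lambda}).$$
If $a$ decays, this is $O((m+1)^N\theta^m)$ for suitable $I$, so $h(za)=0$. By Lemma 3, $z^*\perp L_k$ for all $k\ge1$. ∎

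**Corollary 5.** *$M_h'\cap M=\mathbb C$. In particular, $M$ and $M_h$ are factors.*

*Proof.* Let $z\in M_h'\cap M$, and put $M(\lambda)=\{b\in M:\sigma^h_s(b)=\lambda^{\mathrm is}b\text{ for all }s\}$. Choose a maximal family of nonzero partial isometries $w_\nu\in M(\lambda)$ with orthogonal initial projections. By polar decomposition and maximality, $b=\sum_\nu bw_\nu^*w_\nu$ for all $b\in M(\lambda)$.

The element $z_\lambda=\sum_\nu w_\nu^*zw_\nu$ has norm at most $\|z\|$. Since $bw_\nu^*\in M_h$, we have $bz_\lambda=zb$ for $b\in M(\lambda)$. As $u_{IJ}\in M(Q_IQ_J)$, Proposition 4 applies. ∎

**Corollary 6.** *No ucp map $\Phi:B(L^2)\to M$ is the identity on $A$. In particular, $M$ is not injective.*

*Proof.* The group $\Lambda=\langle g_1,\dots,g_N\mid g_ig_{\bar i}=1\rangle$ is the free product of $\lfloor N/2\rfloor$ copies of $\mathbb Z$ and, for odd $N$, one copy of $\mathbb Z/2$. It is nonamenable because $N\geq3$.

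Put $g_I=g_{i_1}\cdots g_{i_m}$. The matrix $(h(u_{IJ}))$ is the projection onto the invariant vectors. These are spanned by cup diagrams, so $h(u_{IJ})=0$ unless $g_I=1$. By (1), the spaces $\overline{\operatorname{span}}\{u_{IJ}:g_I=g\}$ therefore form an orthogonal decomposition of $L^2$.

Let $\varphi\in\ell^\infty(\Lambda)$ act diagonally on this decomposition. Then $\varphi\,u_{IJ}=u_{IJ}\,\varphi(g_I\,\cdot)$. A map $\Phi$ as in the statement is $A$-bimodular, so
$$\Phi(\varphi)\,u_{IJ}=u_{IJ}\,\Phi(\varphi(g_I\,\cdot)).$$
By Proposition 4, every $\Phi(\varphi)$ is a scalar. The same identity now says that $\Phi$ restricts to an invariant mean on $\Lambda$, a contradiction. ∎

## 4. Exactness and the Akemann–Ostrand property

In this section $N\geq2$. We use Choi's multiplicative domain theorem [BO, §1.5] in the following form.

> **(MD)** If $\Phi$ is ucp and the matrices $(w_{ij})$ and $(\Phi(w_{ij}))$ are both unitary, then every $w_{ij}$ lies in the multiplicative domain of $\Phi$.

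Indeed, the Schwarz inequalities $\Phi(w_{ij})^*\Phi(w_{ij})\le\Phi(w_{ij}^*w_{ij})$ sum over $i$ to $1\le1$, so they are equalities. The same holds for $w_{ij}^*$, summing over $j$.

Define $\mu_{k,l}:L_k\otimes L_l\to L_{k+l}$ by $\mu_{k,l}(b\otimes v)=E_{k+l}(bv)$. Then
$$V_{k,l}=\Big(\frac{d_{k+l}}{d_kd_l}\Big)^{1/2}\mu_{k,l}^*$$
is an isometry. To see this, use (2) to identify $L_n$ unitarily with $\overline{H_n}\otimes H_n$, by $u(\xi,\eta)\mapsto d_n^{-1/2}\,\overline{Q^{-1/2}\xi}\otimes\eta$. Then $V_{k,l}$ becomes the inclusion $H_{k+l}\subset H_k\otimes H_l$ in both factors.

For $b\in L_k$, define the creation operator $\ell(b)=\sum_nE_{n+k}\,b\,E_n$. For $b\in L_1$, the fusion rules give
$$b=\ell(b)+\ell(b^*)^*.\tag{4}$$
For such $b$, associativity gives $\mu_{k+1,l}(\ell(b)\otimes1)=\ell(b)\mu_{k,l}$. Setting $\gamma_n=(d_{n+1}/d_n)^{1/2}$, we obtain
$$V_{k+1,l}^*\,(\ell(b)\otimes1)\,V_{k,l}=\frac{\gamma_{k+l}}{\gamma_k}\,\ell(b)\quad\text{on }L_{k+l}.\tag{5}$$
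Note that $\gamma_n\to q^{-1/2}$.

Given probability measures $\pi_n$ on $\{0,\dots,n\}$, define an isometry $V:L^2\to L^2\otimes L^2$ by
$$V|_{L_n}=\sum_k\pi_n(k)^{1/2}\,V_{k,n-k}.$$
By (5), for $b\in L_1$,
$$V^*(\ell(b)\otimes1)V=\alpha_n\,\ell(b)\ \text{ on }L_n,\qquad \alpha_n=\sum_k\sqrt{\pi_n(k)\pi_{n+1}(k+1)}\;\frac{\gamma_n}{\gamma_k}.\tag{6}$$

**Proof of (AO).** Take $\pi_n$ uniform. Then $\alpha_n\to1$ by Cesàro's theorem. By (4) and (6), $V^*(u_{ij}\otimes1)V-u_{ij}$ is compact. The same computation for right multiplication on the second leg shows that $V^*(1\otimes\mathcal Ju_{ij}\mathcal J)V-\mathcal Ju_{ij}\mathcal J$ is compact.

The matrices $(u_{ij})$ and $(\mathcal Ju_{ij}\mathcal J)$ are unitary. By (MD), the ucp map
$$A\otimes_{\min}A^\circ\to B(L^2)/K(L^2),\qquad X\mapsto V^*XV+K(L^2),$$
is a $*$-homomorphism. It agrees with the product map on generators, and so extends it. ∎

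**Proof of exactness.** Let $X$ be uniformly distributed on $\{m+1,\dots,2m\}$. Take for $\pi_n$ the law of $\min(n,X)$, and call the resulting isometry $V_m$.

Since $\pi_{n+1}(\cdot+1)$ is the law of $\min(n,X-1)$, we have
$$1\ge\sum_k\sqrt{\pi_n(k)\pi_{n+1}(k+1)}\ge\sum_k\min\big(\pi_n(k),\pi_{n+1}(k+1)\big)\ge1-\frac1m.$$
Each nonzero term in (6) has $k=n$ or $n\geq k>m$. Hence $\sup_n|\alpha_n-1|\to0$ as $m\to\infty$.

The ucp maps $\Phi_m(a)=V_m^*(a\otimes1)V_m$ therefore satisfy $\|\Phi_m(u_{ij})-u_{ij}\|\to0$. Applying (MD) to
$$(\Phi_m)_m:A\to\ell^\infty(B(L^2))/c_0(B(L^2))$$
gives $\|\Phi_m(a)-a\|\to0$ for all $a\in A$. Each $\Phi_m$ factors by ucp maps through the matrix algebra $B(L_0\oplus\dots\oplus L_{2m})$. So the inclusion $A\subset B(L^2)$ is nuclear, and $A$ is exact. ∎

## 5. End of the proof of Theorem 1

The remaining steps are standard arguments about operator algebras.

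**Compact operators.** The algebra $D=C^*(A,A^\circ)$ acts irreducibly because $M$ is a factor. So either $K(L^2)\subset D$ or $D\cap K(L^2)=0$.

In the second case, (AO) makes the product map $A\otimes_{\min}A^\circ\to B(L^2)$ continuous. By Arveson's theorem, it has a ucp extension to $B(L^2)\otimes_{\min}A^\circ$, which is $A^\circ$-bimodular. The restriction of this extension to $B(L^2)\otimes1$ takes values in $(A^\circ)'=M$ and fixes $A$. This contradicts Corollary 6.

**Fullness.** By [C2], it suffices to show that every bounded sequence $z_n\in M$ that asymptotically commutes with $M$, $*$-strongly, is asymptotically scalar. Since $z_n$ commutes with $A^\circ$, we have $[z_n,T]\to0$ strongly for every $T\in D$. Take $T=E_0$ and apply the commutator to the vector $1$. This gives $\|z_n-h(z_n)\|_2\to0$. The same holds for $z_n^*$.

**Generalized solidity.** We repeat Ozawa's argument, using two general facts.

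* A diffuse von Neumann algebra with separable predual has a faithful normal state with diffuse centralizer ([CS]; see [HU, §2]).
* Let $\mathcal E:M\to P$ be a normal conditional expectation. If $A$ is locally reflexive and $a\otimes b\mapsto\mathcal E(a)b$ is continuous on $A\otimes_{\min}A^\circ$, then $P$ is injective [Oz, Lemma 5]. Exact C\*-algebras are locally reflexive [BO, Chapter 9].

Let $B\subset M$ be diffuse, with a faithful normal expectation. Compose the expectation with a state given by the first fact, obtaining a state $\psi$ on $M$. Choose a Haar unitary $w\in B$ in the centralizer of $\psi$. Let $\Psi$ be a point-weak\* cluster point of the maps $\frac1n\sum_{k=1}^n\operatorname{Ad}w^k$ on $B(L^2)$.

The map $\Psi$ is $M'$-bimodular. It kills compact operators, since $w^k\to0$ weakly. On $M$ it is the $\psi$-preserving normal expectation $\mathcal E$ onto $P=\{w\}'\cap M$. By (AO), the map $a\otimes b\mapsto\Psi(ab)=\mathcal E(a)b$ is continuous for the minimal norm, so $P$ is injective. The subalgebra $B'\cap M\subset P$ is $\sigma^\psi$-invariant. It is therefore the range of an expectation, and is injective too.

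**Primeness.** If $M=M_1\bar\otimes M_2$ with neither factor of type I, generalized solidity makes both factors injective. Then $M$ is injective, contrary to Corollary 6.

**Invariants.** We use the following results of Connes [C1, §3.2], [C2, §4]. Suppose a full factor with separable predual has a faithful normal almost periodic state whose centralizer is a factor. Then the point spectrum of the modular operator is a group and equals the invariant $\mathrm{Sd}$. Its spectrum equals the invariant $\mathrm S$.

Here $\Delta_hu_{IJ}=Q_IQ_Ju_{IJ}$, so $h$ is almost periodic. The point spectrum is contained in $\Gamma$ and contains its generators $Q_iQ_j$. By Corollary 5, $\mathrm{Sd}(M)=\Gamma$ and $\mathrm S(M)=\overline\Gamma$. This gives the type when $Q\ne1$. When $Q=1$, the state $h$ is a trace on an infinite-dimensional factor, which is thus of type $\mathrm{II}_1$. ∎

## 6. Proof of Theorem 2

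Let $N\geq3$. By (3), $qr<1$. The letter $C$ denotes constants depending only on $F$. An element of $L_0+\dots+L_k$ is said to have *degree at most $k$*.

Let $\alpha,\beta$ run over an orthonormal basis of $H_m$ consisting of eigenvectors of $Q$, with eigenvalues $Q_\alpha,Q_\beta$. Define ucp maps on $A$ by
$$P_m(b)=d_m^{-1}\sum_{\alpha,\beta}Q_\beta\,u(\alpha,\beta)^*\,b\,u(\alpha,\beta).$$
They preserve every ideal. The KMS states are the states $\varphi$ satisfying $\varphi(u_{IJ}b)=Q_IQ_J\varphi(bu_{IJ})$ for $b\in A$. They are $P_m$-invariant, since
$$\varphi(P_m(b))=d_m^{-1}\sum_{\alpha,\beta}Q_\alpha^{-1}\varphi\big(u(\alpha,\beta)u(\alpha,\beta)^*b\big)=\varphi(b).$$

The next lemma replaces rapid decay.

**Lemma 7.** *If $a$ has degree at most $k$, then*
$$\limsup_m\|P_m(a^*a)\|^{1/2}\le C(k+1)\|a\|_2.$$

*Proof.* For a sesquilinear map $X:H_m\times H_m\to B(L^2)$, define the column norm
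$$\|X\|_{(m)}^2=d_m^{-1}\Big\|\sum_{\alpha,\beta}Q_\beta X(\alpha,\beta)^*X(\alpha,\beta)\Big\|.$$
The sum does not depend on the eigenbasis. We have to estimate $\|au\|_{(m)}$. For $\xi,\eta\in H_m$, write
$$u(\xi,\eta)=\sum_{l=0}^mu^{[l]}(\xi,\eta),\qquad u^{[l]}(\xi,\eta)=\sum_{n\geq l}E_{m+n-2l}\,u(\xi,\eta)\,E_n.$$
In particular $u^{[0]}(\xi,\eta)=\ell(u(\xi,\eta))$. Since $\|\mu_{m,n}\|^2=d_md_n/d_{m+n}\le C$, we have $\|\ell(b)\|\le C\|b\|_2$, and hence $\|au^{[0]}\|_{(m)}\le C\|a\|$. By dominated convergence, it suffices to prove
$$\limsup_m\|au^{[0]}\|_{(m)}\le C(k+1)\|a\|_2,\tag{7}$$
$$\|au^{[l]}\|_{(m)}\le C(qr)^l\,\|au^{[0]}\|_{(m-l)}.\tag{8}$$

*Proof of (7).* Let $W_n=\bigoplus_jV_{j,n}:L^2\to L^2\otimes L_n$. It is isometric on levels at least $n$, and we set it to zero on lower levels. By (4) and (5), as $m\to\infty$,
$$\sup_n\big\|\big(W_n^*(u_{ij}\otimes1)W_n-u_{ij}\big)E_{m+n}\big\|\to0.$$
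For $v\in L_{m+n}$ with $m\geq1$, unitarity gives
$$\sum_i\|(u_{ij}\otimes1)W_nv-W_nu_{ij}v\|^2=2\operatorname{Re}\sum_i\big\langle u_{ij}v,\big(u_{ij}-W_n^*(u_{ij}\otimes1)W_n\big)v\big\rangle.$$
Thus $\sup_n\|((b\otimes1)W_n-W_nb)E_{m+n}\|\to0$ for $b=u_{ij}$. Each element of $\mathrm{Pol}$ shifts levels by a bounded amount, so this extends to all $b\in\mathrm{Pol}$. For the same reason we may take adjoints, obtaining
$$\varepsilon_m:=\sup_n\big\|\big(aW_n^*-W_n^*(a\otimes1)\big)|_{L_m\otimes L_n}\big\|\to0.$$

For $b\in L_m$ and $v\in L_n$, we have $\ell(b)v=\|\mu_{m,n}\|\,W_n^*(b\otimes v)$. So $\|a\ell(b)E_n\|\le C(\|ab\|_2+\varepsilon_m\|b\|_2)$. The operators $a\ell(b)E_n$ have orthogonal ranges as $n$ runs through a residue class modulo $2k+1$. Therefore
$$\|a\ell(b)\|\le C(k+1)\big(\|ab\|_2+\varepsilon_m\|b\|_2\big).$$
Now take $b=u(\alpha,\beta)$, and use
$$d_m^{-1}\sum_{\alpha,\beta}Q_\beta\|c\,u(\alpha,\beta)\|_2^2=h(P_m(c^*c))=\|c\|_2^2$$
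with $c=a$ and $c=1$. This proves (7).

*Proof of (8).* Let $T_{m,n,l}:H_m\otimes H_n\to H_{m+n-2l}$ apply $l$ nested caps between the two factors and then project orthogonally. The classical theta-net formula [KL, Chapter 9] says that $T_{m,n,l}T_{m,n,l}^*$ is the scalar
$$\tau_{m,n,l}=\prod_{s=1}^l\frac{[s]\,[m+n-2l+1+s]}{[m-l+s]\,[n-l+s]}.$$
With $T=T_{m,n,l}$ and $\xi',\eta'\in H_n$, it follows that
$$u^{[l]}(\xi,\eta)\,u(\xi',\eta')=\tau_{m,n,l}^{-1}\,u\big(T(\xi\otimes\xi'),T(\eta\otimes\eta')\big).$$

On $H_{m-l}\otimes H_l\supset H_m$, define the sesquilinear map
$$Y(\xi_1\otimes\xi_2,\eta_1\otimes\eta_2)=u^{[0]}(\xi_1,\eta_1)\,u^{[l]}(\xi_2,\eta_2).$$
We have $T_{m,n,l}=T_{m-l,n-l,0}(1\otimes T_{l,n,l})$ on $H_m\otimes H_n$. Hence $u^{[l]}(\xi,\eta)=Y(\xi,\eta)Z$ for $\xi,\eta\in H_m$, where $Z$ is zero on levels below $l$ and acts on $L_n$, $n\geq l$, as the scalar
$$\frac{\tau_{l,n,l}}{\tau_{m,n,l}}=\prod_{s=1}^l\frac{[m-l+s]}{[s]}\cdot\frac{[n-l+1+s]}{[m+n-2l+1+s]}\le\prod_{s\ge1}\frac1{1-q^{2s}}<\infty.$$
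The inequality uses $q^{-j}\le[s+j]/[s]\le q^{-j}/(1-q^{2s})$.

Enlarging $H_m$ to $H_{m-l}\otimes H_l$ only adds positive terms to the sum defining the column norm. So
$$\|au^{[l]}\|_{(m)}^2\le C\,\frac{d_{m-l}d_l}{d_m}\,\|au^{[0]}\|_{(m-l)}^2\,\|u^{[l]}\|_{(l)}^2.$$

Finally, for basis vectors $\alpha,\beta\in H_l$, we have $u^{[l]}(\alpha,\beta)=\ell(u(\alpha,\beta)^*)^*$. By (1) and (2), the vectors $u(\alpha,\beta)^*\in L_l$ are orthogonal, with squared norms $Q_\beta/d_l$. Since $Q_\beta\le r^l$, Bessel's inequality gives
$$\|u^{[l]}\|_{(l)}^2\le\frac{r^{2l}}{d_l^2}\,\sup_n\|\mu_{l,n}\|^2\le C(qr)^{2l}.$$
This proves (8). ∎

**Uniqueness of the KMS state.** Let $\varphi$ be a KMS state. By Lemma 7, for $b$ of degree at most $k$,
$$|\varphi(b)|\le\varphi(b^*b)^{1/2}\le C(k+1)\|b\|_2.$$
Let $a\in L_k$ decay, and let $S$ be the set of all words of length $m$. The KMS identity and unitarity give $\varphi(a)=\varphi(a_{I,S})$. Since $a_{I,S}$ has degree at most $k+2m$, this is $O(m\theta^m)$ for suitable $I$. So $\varphi(a)=0$, and $\varphi=h$ by Lemma 3.

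**Spectral gap.** Put $R=\frac12(\mathrm{id}+P_1)$. We claim that there is $\kappa<1$ such that $\|Rv\|_2\le\kappa\|v\|_2$ for all $v\in\mathrm{Pol}$ with $h(v)=0$.

Suppose not. Since $P_1$ is a contraction for $\|\cdot\|_2$, there are unit vectors $v_n\in\mathrm{Pol}\cap\ker h$ with
$$d_1^{-1}\sum_{i,j}Q_j\|u_{ij}v_n-v_nu_{ij}\|_2^2=2-2\operatorname{Re}\langle v_n,P_1v_n\rangle\to0.$$
Then $\|bv_n-v_nb\|_2\to0$ for all $b\in\mathrm{Pol}$. Let $\omega$ be the limit, along a free ultrafilter, of the vector states of $v_n$ on $B(L^2)$. For $a\in A$, (1) gives
$$\omega(u_{ij}a)=\lim\langle v_nu_{ij}^*,av_n\rangle=Q_iQ_j\lim\langle v_n,av_nu_{ij}\rangle=Q_iQ_j\,\omega(au_{ij}).$$
So $\omega|_A=h$. Hence $\omega(a\rho(b))=h(ab)$ for $a,b\in\mathrm{Pol}$, and $\omega$ agrees on $C^*(A,A^\circ)$ with the vector state of $1$. This algebra contains $E_0$ by Theorem 1, so $\omega(E_0)=1$. But $E_0v_n=0$ for all $n$, a contradiction.

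**Simplicity.** Let $\mathcal I\subsetneq A$ be a closed ideal and $\omega$ a state vanishing on it. Let $\psi$ be a weak\* cluster point of the states $\omega\circ P_m$. Every state $\psi\circ R^n$ vanishes on $\mathcal I$.

If $a$ has degree at most $k$ and $h(a)=0$, then Lemma 7 and the spectral gap give
$$|\psi(R^na)|\le C(k+2n+1)\,\kappa^n\|a\|_2\to0.$$
Thus $\psi\circ R^n\to h$ weak\*, and $h$ vanishes on $\mathcal I$. Since $h$ is faithful on $A$, we conclude that $\mathcal I=0$. ∎
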